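\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\partial}
\newcommand{\x}{\times}
\newcommand{\sm}{\setminus}
\newcommand{\sse}{\subseteq}
\newcommand{\wh}{\widehat}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tb}{\operatorname{tb}}

\begin{document}

\title{Loose Legendrians and one stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sheaves obstruct looseness of a Legendrian $\Lambda$, and the obstruction persists when $\Lambda$ is replaced by its stabilization $\Lambda\x\R$. For every $n\geq2$ we construct infinitely many Legendrian spheres in $\R^{2n+1}$ which are not loose although their stabilizations are. Thus sheaves do not detect looseness in general, whatever the coefficients. The stabilizations are loose for a general reason: after a single stabilization, looseness, overtwistedness and Weinstein flexibility all descend through any Weinstein cobordism which splits homotopically.
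\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Loose Legendrians, introduced by Murphy \cite{loose}, are determined up to isotopy by their formal data. The usual way to show that a Legendrian is not loose is to find a non-zero invariant, such as its contact homology or the category of sheaves with singular support on it. In \cite{arboreal} Murphy proved a converse for closed subsets of the link of a linear arboreal singularity: such a set is loose as soon as its sheaf category vanishes. Behind that theorem lies a general question. Is a Legendrian loose whenever all invariants of this kind vanish?

One has to be generous about coefficients. Ekholm's non-loose spheres \cite{Ek}, the subflexible manifolds of Murphy and Siegel \cite{MuSi}, and the prime-localized domains of Lazarev and Sylvan \cite{LS} are each invisible to one version of Floer theory and detected by another. We will show that no choice of coefficients is enough.

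The \emph{stabilization} of a contact manifold $(Y,\ker\alpha)$ is $Y\x\C$ with the contact form $\alpha+\frac12(u\,dv-v\,du)$, where $w=u+iv$ is the coordinate on $\C$. The stabilization of a Legendrian $\Lambda\sse Y$ is $\Lambda\x\R$. (This is not the operation of adding a zig-zag.) If $\Lambda$ is loose then so is $\Lambda\x\R$, and sheaves for $\Lambda$ pull back to sheaves for $\Lambda\x\R$.

\begin{thm}\label{thm:main}
For every $n\geq2$ there are infinitely many pairwise non-isotopic Legendrian spheres $\Lambda\sse\R^{2n+1}$ which are not loose, but for which $\Lambda\x\R\sse\R^{2n+3}$ is loose. For even $n$ they can be taken in a single formal class. Every sheaf on $\R^{n+1}$ with singular support in such a $\Lambda$ is constant, for sheaves of any rank over any ring or ring spectrum.
\end{thm}

The same spheres escape every obstruction to looseness which is inherited by the stabilization. Their stabilizations are loose because of the following theorem, which holds in arbitrary contact manifolds.

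Call a Weinstein cobordism $Z$ from $Y$ to $Y'$ \emph{split} if there are a retraction $r:Z\to Y$ and a stable isomorphism of complex vector bundles $TZ\cong r^*(TZ|_Y)$ which is the identity over $Y$. A sublevel set $X$ of a Weinstein domain $X^+$ is \emph{split} if the same holds for a retraction $X^+\to X$. Smoothly trivial cobordisms are split. When $Y$ or $X$ is contractible, the condition says only that $TZ$ or $TX^+$ is stably trivial.

\begin{thm}\label{thm:descent}
Let $Z$ be a split Weinstein cobordism from $Y$ to $Y'$, with $\dim Y\geq5$.
\begin{enumerate}
\item[(a)] If a Legendrian $\Lambda\sse Y$ misses the handles of $Z$ and is loose in $Y'$, then $\Lambda\x\R$ is loose in $Y\x\C$.
\item[(b)] If $Y'$ is overtwisted, then $Y\x\C$ is overtwisted.
\end{enumerate}
Similarly:
\begin{enumerate}
\item[(c)] If $X$ is a split sublevel set of a flexible Weinstein domain of dimension at least $6$, then $X\x T^*S^1$ is flexible.
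\end{enumerate}
\end{thm}

Part (b) is a stable analogue of Wand's theorem that Legendrian surgery preserves tightness in dimension $3$ \cite{Wand}. Murphy and Siegel showed that sublevel sets of flexible domains need not be flexible, using twisted symplectic cohomology \cite{MuSi}. Part (c) says that one stabilization restores flexibility under a purely homotopical hypothesis. For instance it applies to every contractible sublevel set of a Weinstein structure homotopic to the standard ball. The stabilization in (a) and (c) cannot be omitted.

\begin{thm}\label{thm:weinstein}
In every dimension $2n+2\geq6$ there are Weinstein domains $X_1$ and $X_2$, each a ball with one critical handle attached, such that $X_i\x T^*S^1$ is flexible and $\dd X_i$ has no flexible filling. The domain $X_1$ is a split sublevel set of a flexible domain. The domain $X_2$ is not a Liouville subdomain of any flexible domain with $c_1=0$.
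\end{thm}

All the examples come from one satellite construction. To a Legendrian sphere $a\sse\R^{2n+1}$ and an integer $q\geq0$ we associate a sphere $\Lambda(a,q)$ disjoint from $a$. Write $X_\Lambda$ for the ball $B^{2n+2}$ with a handle attached along $\Lambda$. The satellite has two properties, which pull in opposite directions.

\begin{prop}\label{prop:loose}
The sphere $\Lambda(a,q)$ becomes loose after Legendrian surgery on $a$.
\end{prop}

\begin{prop}\label{prop:filling}
For $\Lambda=\Lambda(a,q)$, the contact manifold $\dd X_\Lambda$ has a second Weinstein filling $X'$, with
\[
H_n(X';\Z)\cong\begin{cases}\Z/q&n\text{ even},\\ \Z/\gcd(q,2)&n\text{ odd}.\end{cases}
\]
If $q=0$, then $X_a$ is a Liouville subdomain of $X'$.
\end{prop}

The first proposition feeds into Theorem \ref{thm:descent}. The second obstructs looseness, because Lazarev \cite{Laz} and Zhou \cite{Zhou} have shown that a flexible filling controls the other fillings of its boundary. So $\Lambda$ is detected by the fillings of $\dd X_\Lambda$ other than $X_\Lambda$.

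Several ideas are borrowed. Making a sphere loose by adding a vanishing cycle and sliding over it is due to Murphy and Siegel \cite{MuSi}, and the fronts involved are those of \cite{CMP,CM}. When $a$ is the unknot, $X_\Lambda$ is of the kind studied by Maydanskiy and Seidel \cite{MS}. Inequivalent factorizations were used to build fillings by Auroux \cite{Au}, and in high dimensions by Oba \cite{Oba}. Loose skeleta appear in \cite{El}, and Weinstein manifolds are studied up to arbitrarily many stabilizations in \cite{LST}. Lemma \ref{lem:disjoin} is a form of \cite[Lemma 5.3]{arboreal}.

We do not prove that every Legendrian without sheaves is loose after one stabilization. Also, for odd $n$ our infinite family runs through infinitely many formal classes.

\subsection*{Structure of the paper}
Section \ref{sec:background} collects the results we quote. Parts (a) and (b) of Theorem \ref{thm:descent} are proved in Section \ref{sec:subcritical}, and part (c) in Section \ref{sec:skeleta}. Section \ref{sec:satellite}, which is independent of those two, defines $\Lambda(a,q)$ and proves Propositions \ref{prop:loose} and \ref{prop:filling}. Theorems \ref{thm:main} and \ref{thm:weinstein} are deduced in Section \ref{sec:nonloose}.

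\section{Background}\label{sec:background}

We give $\R^{2n+1}$ the contact form $dz-\sum y_i\,dx_i$, and regard it as the complement of a point in $\dd B^{2n+2}$. A Weinstein cobordism is obtained from $Y\x[0,1]$ by attaching finitely many handles of positive index. We allow $Y$ to be non-compact. The stabilization of $(Y,\Lambda)$ does not depend on the contact form, since the map $(y,w)\mapsto(y,e^{f(y)/2}w)$ compensates for replacing $\alpha$ by $e^f\alpha$.

\subsection{Loose Legendrians}

Let $\zeta\sse\R^3$ be the Legendrian arc whose front is a zig-zag. A connected Legendrian of dimension $m\geq2$ is \emph{loose} if it meets some open set in a copy of the model $(\R^3\x T^*\R^{m-1},\zeta\x\R^{m-1})$. A large closed ball in the model contains another copy of the model. We call such a ball a \emph{loose chart}. It meets the Legendrian in a smoothly standard disk. The stabilization of the model is the model of the next dimension.

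A \emph{Legendrian complex} $L$ is a closed set which is a finite union of isotropic submanifolds, its cells, the Legendrian cells being open in $L$. A Legendrian cell is \emph{loose rel $L$} if it has a loose chart meeting no other cell. We use Gromov's $h$-principles for isotropic immersions and subcritical isotropic embeddings \cite{EM,CE}, and the following facts.

\begin{enumerate}
\item[(L1)] Every formal Legendrian embedding is formally isotopic to a $C^0$-close loose Legendrian embedding, and formally isotopic loose embeddings are Legendrian isotopic \cite{loose}. This holds relative to a closed set, and for complexes all of whose Legendrian cells are loose rel the complex \cite[Section 2.3]{arboreal}.
\item[(L2)] If a vertical $2$-disk meets the front of a Legendrian transversely in a zig-zag, then there is a loose chart lying over any neighborhood of that disk \cite[Section 2.2]{CM}.
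\item[(L3)] A Legendrian of dimension $m$ which meets the belt sphere of a handle of index $m$ transversely in one point is loose \cite[Section 2.2]{CM}.
\item[(L4)] Contact $(+1)$-surgery on a loose sphere is overtwisted, and the stabilization of an overtwisted manifold is overtwisted \cite{CMP}. Overtwisted manifolds have no Liouville filling \cite{BEM}.
\end{enumerate}

\subsection{Surgery and Dehn twists}

Let $F\sse Y^{2n+1}$ be a hypersurface on which the contact form restricts to a Liouville form $\lambda$. The Reeb flow gives it a neighborhood $F\x(-\varepsilon,\varepsilon)$ with contact form $dz+\lambda$. A Lagrangian sphere in $F$ is exact, as $n\geq2$. After contracting by the Liouville flow, it has a Legendrian lift close to any chosen level $F\x\{z\}$.

Given parametrized Lagrangian spheres $V_1,\dots,V_k\sse F$ and signs $\epsilon_i$, lift the $V_i$ at increasing levels. Perform Legendrian surgery where $\epsilon_i=1$, and contact $(+1)$-surgery where $\epsilon_i=-1$. Call the result $Y(V_1^{\epsilon_1}\cdots V_k^{\epsilon_k})$. Legendrian surgery on $V$ amounts to cutting along $F$ and gluing the upper side to the lower side by a Dehn twist $t_V$ \cite{Av,CM}. Thus:
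\begin{enumerate}
\item[(S1)] Up to contactomorphism, $Y(V_1^{\epsilon_1}\cdots V_k^{\epsilon_k})$ depends only on the compactly supported symplectic isotopy class of $t_{V_1}^{\epsilon_1}\cdots t_{V_k}^{\epsilon_k}$.
\item[(S2)] In $Y(V)$, the lift of a Lagrangian sphere $K$ above $V$ is isotopic to the lift of $t_V(K)$ below $V$.
\end{enumerate}
Whether $t_V$ is the standard twist or its inverse is a matter of convention, and we will not need to know which.

We have $t_{\phi(V)}=\phi t_V\phi^{-1}$. If $a$ and $b$ meet transversely in one point, then $t_at_bt_a=t_bt_at_b$ up to isotopy, and $t_a(b)$ and $t_a^{-1}(b)$ are isotopic to the two Lagrangian surgeries of $a\cup b$ \cite{Se,KhS}. By the Picard--Lefschetz formula, $t_a^2$ acts trivially on $H_n(F)$ if $n$ is even. If $n$ is odd then $t_a^{\pm2}[b]$ is $[b]+2[a]$ or $[b]-2[a]$.

\subsection{Flexible fillings}

A Weinstein domain of dimension at least $6$ is \emph{flexible} if it is Weinstein homotopic to one whose critical handles are attached along loose spheres. One can then arrange that they are attached to a subcritical domain simultaneously, along a loose link \cite[Chapter 14]{CE}.

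A Liouville filling $W$ of $Y$ is \emph{topologically simple} if $c_1(W)=0$ and $\pi_1Y\to\pi_1W$ is injective. If $\dim Y\geq5$ and $c_1(Y)=0$, then every Weinstein filling $W$ is topologically simple, because $\pi_1Y\cong\pi_1W$ and $H^2(W,Y)=0$.

\begin{thm}[Zhou \cite{Zhou}, building on Lazarev \cite{Laz}]\label{thm:zhou}
Suppose that $Y$ bounds a flexible Weinstein domain $W$ with $c_1(W)=0$. Then every topologically simple Liouville filling of $Y$ has vanishing symplectic homology and the same integral cohomology groups as $W$.
\end{thm}

\section{Subcritical surgery}\label{sec:subcritical}

Stabilization turns every handle into a subcritical one. So the main task is to show that a split subcritical cobordism cannot create a loose chart.

\begin{lemma}\label{lem:disjoin}
Let $L$ be a Legendrian complex in $M$. Let $C\sse M\sm L$ be a closed isotropic submanifold which is either subcritical, or a connected Legendrian which is loose in $M\sm L$. If a cell $e$ is loose rel $L$ in $M$, then it is loose rel $L$ in $M\sm C$. If $L=\varnothing$ and $M$ is overtwisted, then $M\sm C$ is overtwisted.
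\end{lemma}

\begin{proof}
Let $U$ be a loose chart for $e$ rel $L$. Since $(U,U\cap L)$ is a standard disk pair, a smooth isotopy preserving $L$ shrinks $U$ into a small ball about a point of $e$, disjoint from $C$. The inverse isotopy moves $C$ off $U$ inside $M\sm L$, and it is covered by a formal isotropic isotopy.

If $C$ is subcritical, Gromov's $h$-principle gives a $C^0$-close isotropic isotopy. If $C$ is Legendrian, approximate the final formal embedding by a loose one which still misses $U$, and apply (L1) in $M\sm L$. In both cases we get a contact isotopy supported in $M\sm L$ which moves $C$ off $U$. Its inverse takes $U$ to the required chart. For the last statement, let $U$ be a ball containing an overtwisted disk.
\end{proof}

\begin{lemma}\label{lem:cancel}
Let $Z$ be a split Weinstein cobordism from $M$ to $M'$, where $\dim M=2m+1\geq7$. Suppose that all handles have index at most $m$ and miss a Legendrian complex $L\sse M$. If a cell $e$ is loose rel $L$ in $M'$, then it is loose rel $L$ in $M$. If $L=\varnothing$ and $M'$ is overtwisted, then $M$ is overtwisted.
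\end{lemma}

\begin{proof}
We use induction on the number of handles. Let $h$ be the first handle, of index $k\leq m$, with core $D$ and framed attaching sphere $S=\dd D\sse M$.

First we move $S$ to a standard position. Take a small Darboux ball disjoint from $L$. Let $S_0$ be the boundary of a standard isotropic $k$-disk $\Delta$ in it, with its standard framing. The map $r|_D$ is a null-homotopy of $S$ in $M$. The handle trivializes $TZ$ over $D$, and the splitting carries this to a stable trivialization of $TZ|_M$ along the null-homotopy. As $k\leq m$, we are in the stable range for $U(m)$. So these data amount to a homotopy from $S$ to $S_0$ through framed formal isotropic immersions.

By Gromov's $h$-principle this homotopy can be deformed, with fixed ends, to a regular homotopy of framed isotropic spheres. Its trace has dimension $k\leq m$. Hence a generic such regular homotopy is an isotopy and is disjoint from $L$. We may therefore assume that $S=S_0$. Because we followed the homotopy class given by the splitting, we may also assume that $r$ maps $D$ onto $\Delta$, and that over $h$ the bundle isomorphism is the one given by the standard trivializations of the ball and the handle.

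In the level above $h$, the disk $\Delta$ and a parallel copy of $D$ form an isotropic $k$-sphere $C$ which meets the belt sphere once. A handle $h'$ attached along $C$ cancels $h$, and the cancellation is supported over the Darboux ball. By the previous paragraph the splitting extends over $h'$. If $k=m$, then $C$ is a Legendrian, and by (L3) it is loose in the complement of $L$.

The remaining attaching spheres are subcritical, so by general position we may assume they miss $C$. Thus $C$ survives to $M'$. If $k=m$, apply Lemma \ref{lem:disjoin} to the cell $C$ of $L\cup C$ and to each of those attaching spheres in turn. This shows that $C$ is still loose in $M'\sm L$.

Now Lemma \ref{lem:disjoin} gives a loose chart for $e$ rel $L$ in $M'\sm C$, or an overtwisted disk there. It survives the surgery on $C$. After cancelling $h$ against $h'$, the cobordism $Z\cup h'$ is a split cobordism from $M$ with one handle fewer. Its handles still have index at most $m$ and miss $L$, so the inductive hypothesis applies.
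\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}, parts (a) and (b)]
Let $\dim Y=2n+1$. Let $\varphi:Z\to[0,1]$ be the Weinstein function, and add a collar $\{-1\leq\varphi\leq0\}$ below $Y$. In case (a), $\Lambda\x\R$ is loose in $Y'\x\C$. In case (b), $Y'\x\C$ is overtwisted by (L4). Choose $R$ so large that $Y'\x\{|w|<R\}$ contains a loose chart or an overtwisted disk.

Choose a smooth function $g:[0,\infty)\to[0,1]$ which equals $1$ on $[0,R]$, equals $0$ on $[R+1,\infty)$, and has negative derivative in between. Set
\[
\widetilde Z=\{-1\leq\varphi\leq g(|w|)\}\sse Z\x\C,\qquad M'=\{\varphi=g(|w|)\}.
\]
The product Liouville field is transverse to $M'$. Indeed, it does not decrease $\varphi$ or $-g(|w|)$. It strictly increases the first where $\varphi\in\{0,1\}$, and the second where $0<g<1$. Its zeros are the points $(p,0)$ with $p$ critical in $Z$, and the index is that of $p$.

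So $\widetilde Z$ is a Weinstein cobordism from $Y\x\C$ to $M'$, of dimension $2n+4$, whose handles have index at most $n+1$. It deformation retracts onto the union of $Y\x\C$ and $Z\x\{0\}$, so it is split.

The contact manifold $M'$ contains $Y'\x\{|w|<R\}$. In case (a), the product of $\R$ with the Liouville cylinder over $\Lambda$ is invariant under the flow and misses the handles. It identifies $\Lambda\x\R\sse Y\x\C$ with a Legendrian in $M'$ which agrees with $\Lambda\x\R$ in $Y'\x\{|w|<R\}$. That Legendrian is loose. In case (b), $M'$ is overtwisted. Apply Lemma \ref{lem:cancel} with $m=n+1$.
\end{proof}

\section{Loose skeleta}\label{sec:skeleta}

Let $(X,\lambda)$ be a Weinstein domain of dimension $2N\geq6$, with completion $\wh X$. We assume, as holds generically, that no attaching sphere meets the belt sphere of a critical handle. The skeleton $c=c(X)$ is then a Legendrian complex in the contactization $(\wh X\x\R,dz+\lambda)$. Its Legendrian cells are the stable manifolds of the critical points of index $N$.

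Let $\rho_t$ be the product of the backward Liouville flow with $z\mapsto e^{-t}z$. This is a contact flow which preserves each cell, and it eventually takes any compact set into any neighborhood of $c$. We say that $X$ has \emph{loose skeleton} if every Legendrian cell is loose rel $c$ in $\wh X\x\R$.

\begin{lemma}\label{lem:cylinder}
Suppose that $X$ is obtained from a subcritical domain with boundary $Y$ by attaching handles along a Legendrian link $\Lambda$. If each component of $\Lambda\x\R$ is loose rel $\Lambda\x\R$ in $Y\x\C$, then $X$ has loose skeleton.
\end{lemma}

\begin{proof}
The Liouville flow embeds the symplectization $(\R\x Y,e^t\alpha)$ in $\wh X$, where it meets $c$ in $\R\x\Lambda$. With $s=e^{-t}$, the contact structure on its contactization is the kernel of $\alpha+s\,dz$, for $s>0$. Let $\psi^\tau$ be the Reeb flow of $\alpha$. For any $u_0$, the map
\[
(y,u+iv)\longmapsto\bigl(\psi^{-uv/2-u_0v}(y),\ s=u+u_0,\ z=v\bigr)
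\]
pulls this form back to $\alpha+\frac12(u\,dv-v\,du)$, and pulls $c$ back to $\Lambda\x\R$. It is defined for $u>-u_0$. For large $u_0$ its domain contains the given loose charts.
\end{proof}

The next lemma concerns every Weinstein structure in a flexible homotopy class, including those whose attaching spheres are not loose.

\begin{lemma}\label{lem:flexible}
A flexible Weinstein domain $X$ has loose skeleton.
\end{lemma}

\begin{proof}
The domain $X$ is homotopic to a domain $P$ whose critical handles are attached along a loose link. By Lemma \ref{lem:cylinder}, $P$ has loose skeleton. The homotopy gives an exact symplectomorphism of completions \cite[Chapter 11]{CE}, and hence a contactomorphism $\wh P\x\R\cong\wh X\x\R$. Enlarge $P$ inside $\wh P$ and choose $T$ so that $U=P\x[-T,T]$ contains, in its interior, both $c(X)$ and loose charts for all cells of $c(P)$.

We claim that two contact embeddings $\psi_0,\psi_1:U\to\wh X\x\R$ are contact isotopic if they are formally isotopic. Here a formal isotopy is a smooth isotopy, together with a deformation of its differential, fixed at the ends, to isomorphisms of almost contact structures.

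Apply Gromov's $h$-principle to the framed cores of the subcritical handles of $P$, in order. After a contact isotopy, $\psi_0$ and $\psi_1$ agree near the subcritical part of $c(P)$, and the formal isotopy is stationary there. The two embeddings of the Legendrian cells are now formally isotopic relative to that neighborhood. Both are loose, since the charts lie in $U$. By (L1) we may arrange that $\psi_0=\psi_1$ on $c(P)$. By uniqueness of Legendrian neighborhoods we may arrange this on a neighborhood of $c(P)$. Precomposing with the flow which contracts $U$ towards $c(P)$ proves the claim.

Now replace a small disk in each Legendrian cell of $c(X)$ by a loose disk, formally isotopic to it rel boundary, inside a ball which meets no other cell. Call the resulting complex $c'$. The Legendrian neighborhood theorem gives a contact embedding $\psi$ of a neighborhood of $c(X)$ with $\psi(c(X))=c'$, and $\psi$ is formally isotopic to the inclusion.

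For large $t$, the set $\rho_t(U)$ lies in that neighborhood, where $\rho_t$ is the contracting flow of $X$. It still contains $c(X)$. By the claim, $\psi$ is contact isotopic to the inclusion on $\rho_t(U)$. So an ambient contact isotopy takes $c(X)$ to $c'$, cell by cell, and the Legendrian cells of $c(X)$ are loose.
\end{proof}

The contact boundary of $X\x\C$ is the open book with page $\wh X$ and trivial monodromy. The complement of its binding is $(\wh X\x S^1,\lambda+d\theta)$. Let $L(X)=c(X)\x\{0,\pi\}$, which is a Legendrian complex there.

\begin{lemma}\label{lem:product}
If every Legendrian cell of $c(X)\x\{0\}$ is loose rel $L(X)$ in $\dd(X\x\C)$, then $X\x T^*S^1$ is flexible. This holds in particular if $X$ has loose skeleton.
\end{lemma}

\begin{proof}
View $T^*S^1$ as a disk with a $1$-handle attached at the angles $0$ and $\pi$. Then $X\x T^*S^1$ is obtained from the subcritical domain $X\x\C$ by attaching one handle for each cell $e$ of $c(X)$. This handle has index $\dim e+1$, and its stable manifold meets $\dd(X\x\C)$ in $e\x\{0,\pi\}$.

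Attach the subcritical ones first. A loose chart for $e\x\{0\}$ rel $L(X)$ misses their stable manifolds. So the Liouville flow carries it to a loose chart for the attaching sphere of the critical handle belonging to $e$, disjoint from the other attaching spheres.

For the last statement, use $\rho_t$ to move the charts into $\wh X\x(-1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}, part (c)]
Let $X\sse X^+$ be the given sublevel set, of dimension $2N$. After cancelling any handles of index $0$ in $X^+\sm X$, the domain $X^+\x\C$ is obtained from $X\x\C$ by a cobordism $Z$ with handles of index between $1$ and $N$. They are attached in the binding, so they miss $L(X)$.

The splitting of $X\sse X^+$ gives a map $Z\to X\x\C$ which is the identity on $\dd(X\x\C)$, covered by a stable isomorphism of tangent bundles. The pair $(X\x\C,\dd(X\x\C))$ is $(N+1)$-connected, so this map can be deformed into the boundary. Hence $Z$ is split.

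In $\dd(X^+\x\C)$, the complex $L(X)$ is a union of cells of $L(X^+)$. By Lemma \ref{lem:flexible}, and the flow $\rho_t$ as above, the Legendrian cells of $c(X)\x\{0\}$ are loose there rel $L(X)$. By Lemma \ref{lem:cancel} the same is true in $\dd(X\x\C)$. Apply Lemma \ref{lem:product}.
\end{proof}

\section{The satellite}\label{sec:satellite}

Let $a\sse\R^{2n+1}$ be a Legendrian sphere, with $n\geq2$. After an isotopy, its front meets the box $Q=\{|x|\leq3,\ |z|\leq1\}$ exactly in the flat sheet $\{z=0\}$.

Fix $q\geq0$. Let $b$ be a standard unknot whose front is a flying saucer over the ball $\{|x|\leq2\}$, contained in $\{|z|<1/3\}$. We require its lower sheet and its cusp edge to lie in $\{z<0\}$. Its upper sheet is the graph of a function $f$, which we choose so that:
\begin{itemize}
\item[--] $f(x)=-|x|^2$ near the origin, and $f(x_1,0,\dots,0)<0$ for $x_1>0$;
\item[--] the other critical points of $f$ with $f\geq0$ are $q$ non-degenerate local maxima, with positive values.
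\end{itemize}
When $q=0$ we take $f<0$ away from the origin. The spheres $a$ and $b$ meet in one point, over the origin. Near it their Lagrangian projections are $\{y=0\}$ and $\{y=-2x\}$, which are transverse.

The Lagrangian projection of $a\cup b$ extends to a symplectic immersion of a small plumbing $F$ of two copies of $T^*S^n$. Give $F$ a Liouville form $\lambda$ with skeleton $a\cup b$. As $F$ is simply connected, the immersion lifts to a map $F\to\R^{2n+1}$ which pulls the contact form back to $\lambda$ and restricts to the inclusion of $a\cup b$. After shrinking $F$ this is an embedding. We can therefore use (S1) and (S2), with levels given by small vertical translations. We define
\[
\Lambda(a,q)=\text{the lift of }t_a^{-2}(b)\text{ at a level above }a.
\]

\begin{proof}[Proof of Proposition \ref{prop:loose}]
The two Lagrangian surgeries of $a\cup b$ replace a small neighborhood of the intersection point by
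\[
\{(x,y)=(\xi(s)\theta,\eta(s)\theta):\theta\in S^{n-1}\}.
\]
Here the plane curve $(\xi,\eta)$ rounds the corner between the ray $\{\xi>0,\ \eta=0\}$ and one of the two rays of the line $\eta=-2\xi$. Let $K$ be the surgery which uses the ray with $\xi>0$. We can round that corner so that $\xi$ has a single critical point, a positive minimum.

The front of a lift of $K$ is then obtained from those of $a$ and $b$ as follows. Remove a small disk about the origin from the flat sheet of $a$ and from the upper sheet of $b$. Join the two boundaries by a ring of cusps, shifting the fronts vertically by small constants.

Lift $K$ at a level below $a$, and consider its front over the ray $\{(x_1,0,\dots,0):x_1>0\}$, inside $Q$. The flat sheet runs inwards from $x_1=3$ to the ring of cusps. The upper sheet of $b$ runs outwards from there to $x_1=2$. The lower sheet of $b$ runs inwards again. This is a zig-zag. It lies in a vertical disk which meets no other part of the front, and which lies below the flat sheet of $a$ itself. By (L2), the lift of $K$ below $a$ has a loose chart which misses $a$, and so it is loose after surgery on $a$.

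Next we check that $K$ is $t_a^{-1}(b)$ rather than $t_a(b)$. If it were $t_a(b)$, then by (S2) the lift of $b$ above $a$ would be loose in $\dd X_a$. But that lift is a standard unknot disjoint from $a$. So it bounds a Lagrangian disk in $B^{2n+2}$, and hence in $X_a$. Removing a neighborhood of this disk gives a Liouville filling of its $(+1)$-surgery, contradicting (L4).

Finally, by (S2), after surgery on $a$ the sphere $\Lambda(a,q)$ is isotopic to the lift of $t_a\,t_a^{-2}(b)=K$ below $a$.
\end{proof}

For $\beta,\gamma\in H_n(F)$, let $\ell(\beta,\gamma)$ be the linking number of $\beta$ at a lower level with $\gamma$ at a higher level. This is a bilinear form, and $\ell(b,b)=\pm1$ is the Thurston--Bennequin invariant of the unknot.

Translate $b$ downwards inside $Q$ until it lies below the flat sheet. It crosses $a$ once at each critical point of $f$ with $f\geq0$. All these crossings have the same sign $\sigma$, because all these points are non-degenerate maxima. The crossing at the origin counts only if $b$ starts above $a$. Since linking of $n$-spheres is $(-1)^{n+1}$-symmetric, we get
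\begin{equation}\label{eq:linking}
\ell(b,a)=\sigma q,\qquad \ell(a,b)=(-1)^{n+1}\sigma(q+1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:filling}]
The braid relation can be written $t_a^{-1}(t_bt_a)=(t_bt_a)t_b^{-1}$. Using it twice gives $t_a^{-2}t_bt_a=t_bt_at_b^{-2}$. Put $V=t_a^{-2}(b)$ and $d=t_b^2(a)$. Then
\[
t_V=t_a^{-2}t_bt_a^2=t_bt_at_b^{-2}t_a=t_b^{-1}\,t_d\,t_a .
\]
By (S1), $\dd X_\Lambda$ is obtained from $S^{2n+1}$ by $(+1)$-surgery on a lift of $b$, and Legendrian surgery on lifts of $d$ and $a$ above it.

The lift of $b$ is a standard unknot. Its $(+1)$-surgery bounds the complement $X_0$ of the standard Lagrangian disk in the ball, which is a subcritical Weinstein domain diffeomorphic to $S^n\x D^{n+2}$. Let $X'$ be $X_0$ with handles attached along $d$ and $a$. This is a Weinstein filling of $\dd X_\Lambda$.

The class in $H_n(X_0)=\Z$ of a sphere disjoint from $b$ is its linking number with $b$. So $H_n(X')$ is the quotient of $\Z$ by $\ell(b,a)$ and $\ell(b,d)$. For even $n$ we have $[d]=[a]$, and both numbers equal $\sigma q$. For odd $n$ we have $[d]=[a]\pm2[b]$, and they are $\sigma q$ and $\sigma q\pm2$. This gives the stated groups.

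If $q=0$, the lift of $b$ lies over the lower half of $Q$, which is a Darboux ball disjoint from the lift of $a$. So attaching the handle along $a$ to $X_0$ gives the boundary connected sum of $X_0$ and $X_a$. This contains $X_a$.
\end{proof}

\section{Non-looseness}\label{sec:nonloose}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a$ be a loose sphere formally isotopic to the standard unknot, and put $\Lambda_q=\Lambda(a,q)$. The cobordism given by a handle along $a$ has stably trivial tangent bundle, as it does for the unknot, so it is split. By Proposition \ref{prop:loose} and Theorem \ref{thm:descent}(a), each $\Lambda_q\x\R$ is loose.

Assume that $q\neq1$ if $n$ is even, and that $q$ is even if $n$ is odd. The domain $X_{\Lambda_q}$ is homotopy equivalent to $S^{n+1}$, so it has $c_1=0$ and $H_n=0$. By Proposition \ref{prop:filling}, its boundary has another Weinstein filling with $H_n\neq0$. By Theorem \ref{thm:zhou}, that boundary has no flexible filling. So $\Lambda_q$ is not loose.

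Suppose that $n$ is odd. Then $[\Lambda_q]=[b]\pm2[a]$ in $H_n(F)$, and \eqref{eq:linking} gives
\[
\tb(\Lambda_q)=\ell(b,b)+4\ell(a,a)\pm2(2q+1).
\]
Since $a$ is fixed, this takes infinitely many values as $q$ runs through the even numbers.

Suppose that $n$ is even. Then $[\Lambda_q]=[b]$, so $\lk(a,\Lambda_q)=\pm(q+1)$. We claim that, for any parametrization of $\Lambda_q$, every Weinstein filling $W$ of $\dd X_{\Lambda_q}$ satisfies
\begin{equation}\label{eq:bound}
H_n(W)\otimes\Z/(q+1)=0 .
\end{equation}
Let $X^+$ be the ball with handles attached along both $a$ and $\Lambda_q$. It is flexible, because $a$ is loose and $\Lambda_q$ is loose in $\dd X_a$. It has $c_1=0$ and $H_n=0$. Attaching a handle to $W$ along $a$ gives another Weinstein filling of $\dd X^+$, which has $H_n=0$ by Theorem \ref{thm:zhou}.

On the other hand, $H_n(\dd W)$ is generated by the meridian of $\Lambda_q$, and it surjects onto $H_n(W)$ because $W$ is Weinstein. The class of $a$ is $\pm(q+1)$ times the meridian. This proves \eqref{eq:bound}.

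Choose integers $2\leq q_1<q_2<\cdots$ such that $q_i$ divides $q_j+1$ whenever $i<j$. For $i<j$, the surgery on $\Lambda_{q_i}$ has a Weinstein filling with $H_n=\Z/q_i$, and by \eqref{eq:bound} no surgery on $\Lambda_{q_j}$ does. So the $\Lambda_{q_i}$ are pairwise non-isotopic. For even $n$ there are only finitely many formal classes of Legendrian spheres in $\R^{2n+1}$ \cite[Appendix A]{loose}. Hence infinitely many of the $\Lambda_{q_i}$ lie in one class.

It remains to treat sheaves. Write $\Lambda=\Lambda_q$. A loose chart for $\Lambda\x\R$ is compact, so the closed Legendrian $\Lambda\x S^1\sse J^1(\R^n\x S^1)$ is loose too. A sheaf with singular support in $\Lambda$ pulls back to one with singular support in $\Lambda\x S^1$. We recall why the latter is locally constant.

By (L1), $\Lambda\x S^1$ is isotopic to a Legendrian whose front has a zig-zag in an otherwise empty open set. Sheaves are transported along the isotopy by \cite{GKS}; see \cite{NS} for general coefficients. Crossing the three sheets of the zig-zag gives three composable maps of stalks. The two cusps show that both composites of two consecutive maps are invertible. By the $2$-out-of-$6$ property all three maps are invertible, so the microstalks vanish there. As the Legendrian is connected, they vanish everywhere.
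\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
Let $X_1=X_{\Lambda(a,0)}$ with $a$ the loose sphere above, and let $X_2=X_{\Lambda(a,0)}$ with $a$ the standard unknot. As in the previous proof, in both cases the attaching sphere has loose stabilization and $\dd X_i$ has no flexible filling. By Lemmas \ref{lem:cylinder} and \ref{lem:product}, $X_i\x T^*S^1$ is flexible.

The domain $X_1$ is a sublevel set of the flexible domain $X^+$ above. Up to homotopy, $X^+$ is the wedge of $X_1$ with a sphere over which the tangent bundle is stably trivial. So $X_1$ is split.

Suppose that $X_2$ is a Liouville subdomain of a flexible domain $P$ with $c_1(P)=0$. Replace $X_2$ by the filling $X'$ of Proposition \ref{prop:filling}, to obtain a Liouville filling $P'$ of $\dd P$. The spaces $X_2$, $X'$ and $\dd X_2$ are simply connected, and $c_1(X')=0$. By the van Kampen and Mayer--Vietoris theorems, $P'$ is topologically simple. So its symplectic homology vanishes, by Theorem \ref{thm:zhou}. But $P'$ contains $X_a=D^*S^{n+1}$ as a Liouville subdomain, so its symplectic homology is non-zero by Viterbo's theorem \cite{Vit}. This is a contradiction.
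\end{proof}

\end{document}
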